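\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}

\def\N{\mathbb N}
\def\m{\mathfrak m}
\def\O{\mathcal O}
\def\W{\mathcal W}
\def\P{\mathcal P}
\def\gr{{\rm gr}}
\def\ex{{\rm ex}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Finite generation and the Jacobson radical of Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer in the negative the question whether the Jacobson radical of a finitely generated Noetherian algebra must be nilpotent. Over every countable field we construct a finitely generated algebra which is a local principal ideal domain with nonzero radical. More generally, every countable commutative Noetherian local ring containing a field has a faithfully flat extension which is Noetherian, local, and generated as a ring by four elements. The rings are obtained by imposing infinitely many cheap relations on special elements, in loose analogy with a scheme of Osin and Thom for groups.
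\end{abstract}

\section{Introduction}

Let $k$ be a field and let $R$ be an \emph{affine}, that is, finitely generated, $k$-algebra. We write $J(R)$ for its Jacobson radical. If $R$ is commutative, then Hilbert's Nullstellensatz gives
\begin{equation}\label{nilp}
J(R)^n=0\quad\text{for some } n.
\end{equation}
The purpose of this paper is to decide whether (\ref{nilp}) holds for all affine Noetherian algebras. Throughout, ``Noetherian'' means left and right Noetherian.

There is a good deal of positive evidence. Property (\ref{nilp}) holds for affine PI algebras by the Razmyslov--Kemer--Braun theorem \cite{Br}. It holds for Noetherian algebras to which generic flatness applies, such as enveloping algebras of finite dimensional Lie algebras \cite{Du,ASZ}. Over an uncountable field, Amitsur \cite{Am} proved that the radical of every affine algebra is nil. Nil ideals of Noetherian rings are nilpotent by Levitzki's theorem, so (\ref{nilp}) holds for all affine Noetherian algebras over such a field.

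Over countable fields, Beidar \cite{Be} found affine algebras whose radical is not nil, and Smoktunowicz and Bartholdi \cite{SB} found examples of Gelfand--Kirillov dimension two. These constructions do not yield Noetherian algebras, and to our knowledge the Noetherian case has remained open. See \cite[Appendix]{GW} and \cite[Chapter 9]{MR} for background. A recent preprint \cite{OAI} constructs an infinite dimensional affine division algebra over a certain countable field (see \cite{GL} for the history of that problem). This is a new kind of affine Noetherian algebra, but its radical is zero.

We show that the radical can be the unique maximal ideal of a domain.

\begin{thm}\label{main1}
Let $k$ be a countable field and let $d\ge1$. There exists a Noetherian local domain $\Lambda$ with the following properties.
\begin{enumerate}
\item[(a)] $\Lambda$ is generated as a ring by four elements.
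\item[(b)] The center of $\Lambda$ contains the polynomial ring $k[t_1,\dots,t_d]$, and $J(\Lambda)=t_1\Lambda+\dots+t_d\Lambda$.
\item[(c)] The graded ring of the $J(\Lambda)$-adic filtration is $\Delta[t_1,\dots,t_d]$, where $\Delta$ is the division ring $\Lambda/J(\Lambda)$.
\end{enumerate}
If $d=1$, then the nonzero one-sided ideals of $\Lambda$ are exactly the ideals $t_1^n\Lambda$, $n\ge0$.
\end{thm}

Combining this with Amitsur's theorem, we obtain the answer over every field.

\begin{cor}\label{cor1}
Every affine Noetherian $k$-algebra has nilpotent Jacobson radical if and only if $k$ is uncountable.
\end{cor}

In fact, finite generation places no restriction on the countable equicharacteristic local rings that can occur as bases of Noetherian local rings.

\begin{thm}\label{main2}
Let $(C,\m)$ be a countable commutative Noetherian local ring containing a field. Then $C$ lies in the center of a Noetherian local ring $R$ such that $R$ is generated as a ring by four elements, $R$ is faithfully flat over $C$, and $J(R)=\m R$.
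\end{thm}

Theorem \ref{main1} also gives an affine version of Herstein's counterexample \cite{He} to the one-sided Jacobson conjecture.

\begin{cor}\label{cor2}
Over every countable field there is an affine right Noetherian algebra $T$ with $\bigcap_n J(T)^n\ne0$.
\end{cor}

Our method resembles in outline the construction of simple groups with large first $\ell^2$-Betti number by Osin and Thom \cite{OT}. They list countably many membership requirements and meet each one by a relation $u^q=1$ on a new special element $u$. For large $q$ this relation is almost invisible to a semicontinuous invariant, which therefore survives in the limit. It still has its full algebraic effect, because $q$ is invertible modulo the order of the generators.

We use a valuation in place of $\ell^2$-invariants. To force an element $T$ into the ring, we impose a relation
\begin{equation}\label{cheap}
[z,y_i]=h^NT.
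\end{equation}
Here $z$ is a generator, $y_i$ is a new special element, and $h$ is central and small. For large $N$ this moves $z$ so little that the leading exponents fixed at earlier steps do not change. It still puts $T$ into the ring, because $h^{-1}$ is one of the generators. The elements $T$ needed for the Noetherian property depend on $z$, and they exist only when certain coefficients vanish exactly. For this reason we carry a whole analytic family of values of $z$ through the induction.

Several ingredients have earlier sources. Encoding a countable set by commutators with one element is in the spirit of Higman, Neumann and Neumann \cite{HNN}. Section 3 rests on Cohn's theory of firs \cite{Co}. Lemma \ref{div} is the Grauert--Hironaka division theorem \cite{Gr} with parameters. Building Noetherian subrings of a complete local ring one condition at a time is familiar from the work of Heitmann \cite{Hei}. A space of deformations is also carried through an induction in \cite{OAI}, but we use no result of that paper.

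\section{Preliminaries}

We need two results from \cite{Co}. The first is in \cite[\S7.5]{Co}. The second combines \cite[\S\S2.4, 2.6, 7.5]{Co}.

\begin{lem}\label{free}
The free algebra $k\langle Y\rangle$ embeds in a division ring, the free field on $Y$, which is the universal localization of $k\langle Y\rangle$ at the set of full matrices.
\end{lem}

\begin{lem}\label{fir}
Let $R_0\subseteq R_1\subseteq\cdots$ be an exhaustive filtration of a ring $R$, where $R_0$ is a division ring. Suppose that $\gr R$ is the tensor ring of an $R_0$-bimodule. Then $R$ satisfies the weak algorithm. Hence $R$ is a fir and embeds in a division ring.
\end{lem}

For the rest of this section, let $E$ be a division $k$-algebra. Put
$$K=k((h)),\qquad D=E((h)),$$
where $h$ is a central variable, and let $|a|=2^{-{\rm ord}_h a}$. Then $D$ is a division ring and an ultrametric Banach algebra over $K$. Write $t=(t_1,\dots,t_d)$ for a tuple of central variables. We give $D[[t]]$ the topology of coefficientwise convergence. It is a topological ring, and its topology comes from a complete ultrametric.

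We use the standard theory of analytic maps between ultrametric Banach spaces over $K$ \cite[\S\S4--5]{Bo}. Let $V$ be such a space and let $r>0$. Denote by $\O_r$ the Banach algebra of series $f=\sum_n f_n$, where $f_n\colon V\to D$ is a continuous homogeneous polynomial map of degree $n$ and $\|f_n\|r^n\to0$. Here $\|f_n\|$ is the infimum of the norms of the $n$-linear maps with diagonal $f_n$, and $\|f\|=\max_n\|f_n\|r^n$. A nonzero element of $\O_r$ does not vanish identically on any neighborhood of $0$.

By a \emph{germ on $V$} we mean the germ at the origin of an analytic map $F\colon V\times K^d\to D$. We write it as $F(\zeta,t)$. The facts that we need are the following.

\begin{enumerate}
\item[(A1)] Sums, products and compositions of analytic maps are analytic.
\item[(A2)] (Implicit functions.) Let $\Phi(p,u)$ be a $D$-valued analytic map near the origin of $P\times D$, where $P$ is a Banach space. Suppose that $\Phi(0,0)=0$ and $\partial_u\Phi(0,0)={\rm id}$. Then the zero set of $\Phi$ near the origin is the graph of an analytic map $u=\rho(p)$.
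\item[(A3)] The germs on $V$ are exactly the series
$$F(\zeta,t)=\sum_{\alpha\in\N^d}F_\alpha(\zeta)t^\alpha$$
such that, for some $r,c>0$, all $F_\alpha$ lie in $\O_r$ and $\|F_\alpha\|\le c^{|\alpha|+1}$. In particular, the Taylor coefficients of $t\mapsto F(\zeta,t)$ depend continuously on $\zeta$.
\end{enumerate}
Put $\widehat F=\sum_\alpha F_\alpha(0)t^\alpha\in D[[t]]$. The map $F\mapsto\widehat F$ is a ring homomorphism.

Fix positive real numbers $\lambda_1,\dots,\lambda_d$ that are linearly independent over $\mathbb Q$. Write $\alpha\prec\beta$ if $\lambda\cdot\alpha<\lambda\cdot\beta$. This is a well-ordering of $\N^d$ compatible with addition. The \emph{exponent} $\ex(f)$ of a nonzero series $f\in D[[t]]$ is the least $\alpha$ for which $t^\alpha$ occurs in $f$. We put $\ex(0)=\infty$.

A germ $F$ is \emph{stable of exponent $\alpha\in\N^d$} if $F_\beta=0$ for all $\beta\prec\alpha$ and $F_\alpha(0)\ne0$. The zero germ is stable of exponent $\infty$.

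Let $\varphi$ be an analytic map from a neighborhood of the origin of $V'\times K^d$ to $V$. If $\varphi(0,0)$ is close enough to $0$, then a chosen representative of $F$ defines a germ on $V'$, namely
$$F^\varphi(\zeta,t)=F(\varphi(\zeta,t),t).$$

\begin{lem}\label{persist}
Suppose that $F$ is stable of exponent $\alpha$. If $\varphi(0,0)$ is close enough to $0$, then $F^\varphi$ is stable of exponent $\alpha$.
\end{lem}

\begin{proof}
This is clear for $\alpha=\infty$. Otherwise, Dickson's lemma shows that the set $\{\beta\mid\beta\succeq\alpha\}$ is a finite union of sets $\beta_l+\N^d$, where $\beta_1=\alpha$ and $\beta_l\succ\alpha$ for $l>1$. By (A3) we can write $F=\sum_l t^{\beta_l}G_l$, where the $G_l$ are germs and $G_1(\zeta,0)=F_\alpha(\zeta)$. Then $F^\varphi=\sum_l t^{\beta_l}G_l^\varphi$ has no terms below $\alpha$. Its coefficient of $t^\alpha$ takes the value $F_\alpha(\varphi(0,0))$ at $\zeta=0$. This value is nonzero when $\varphi(0,0)$ is small.
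\end{proof}

\begin{lem}\label{div}
Let $G_1,\dots,G_s$ be stable germs of exponents $\alpha_1,\dots,\alpha_s\in\N^d$, and let $\Gamma=\bigcup_l(\alpha_l+\N^d)$. For every germ $F$ there are germs $Q_1,\dots,Q_s,H$ such that
$$F=\sum_l Q_lG_l+H\qquad\text{and}\qquad H_\beta=0\ \text{ for all }\beta\in\Gamma.$$
The same holds with $G_lQ_l$ in place of $Q_lG_l$.
\end{lem}

\begin{proof}
Choose $r$ so small that (A3) applies to all the given germs and each $(G_l)_{\alpha_l}$ is invertible in $\O_r$. The latter is possible because $(G_l)_{\alpha_l}(0)\ne0$. After multiplying $G_l$ on the left by the inverse of this coefficient, we may assume that $(G_l)_{\alpha_l}=1$.

For $0<\eta<1$, let $\mathcal B_\eta$ be the Banach algebra of series $\sum f_\alpha t^\alpha$ with $f_\alpha\in\O_r$ and $\|f_\alpha\|\eta^{\lambda\cdot\alpha}\to0$. Its norm is $\max_\alpha\|f_\alpha\|\eta^{\lambda\cdot\alpha}$. By (A3), its elements are germs, and it contains $F,G_1,\dots,G_s$ for small $\eta$. The numbers $\lambda\cdot(\beta-\alpha_l)$ with $\beta\succ\alpha_l$ are bounded away from $0$ and grow linearly with $|\beta|$. So the bound in (A3) gives, for small $\eta$,
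$$\|G_l-t^{\alpha_l}\|\le\tfrac12\,\eta^{\lambda\cdot\alpha_l},\qquad l=1,\dots,s.$$

Let $f\in\mathcal B_\eta$. Sorting its monomials, we write $f=\sum_l q_lt^{\alpha_l}+f'$, where $f'$ is supported outside $\Gamma$, $\|f'\|\le\|f\|$, and $\|q_l\|\eta^{\lambda\cdot\alpha_l}\le\|f\|$. Then
$$\Big\|f-\sum_l q_lG_l-f'\Big\|\le\tfrac12\|f\|.$$
Apply this to $f=F$, then to the resulting error, and so on. Summing the geometrically convergent series gives $Q_1,\dots,Q_s$ and $H$. The right-handed version is symmetric.
\end{proof}

\section{Special elements of division rings}

Let $E$ be a division $k$-algebra. We call a sequence $y_1,y_2,\ldots$ in $E$ \emph{special} if there are $k$-linear maps $s_i\colon E\to E$, $i\ge1$, such that
\begin{equation}\label{special}
[s_i(a),y_j]=\delta_{ij}\,a\qquad\text{for all } a\in E \text{ and } i,j\ge1.
\end{equation}
Thus a commutator with one term of the sequence can be prescribed without disturbing the others. In this section we find a special sequence inside a subring with two generators. The first lemma is a variant of a standard construction from the theory of the weak algorithm. We include a proof for completeness.

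\begin{lem}\label{pointed}
Let $B$ be a division $k$-algebra. Let $M$ be a $B$-bimodule, centralized by $k$, which contains $B$ as a sub-bimodule. Then there are a division $k$-algebra $B'\supseteq B$ and a $B$-bimodule map $M\to B'$ which is the identity on $B$.
\end{lem}

\begin{proof}
Let $e$ denote the element $1\in B$ regarded as an element of $M$. Let $R$ be the quotient of the tensor ring $T_B(M)$ by the relation $e=1$, filtered by tensor degree. Choose $U\subseteq M$ such that $\{e\}\cup U$ is a right $B$-basis of $M$. The monomials in $U$ of length at most $n$ span $R_n$ as a right $B$-space. We claim that they are right linearly independent.

Let $L$ be the right $B$-space with basis the set of all words in $U$. Let $L_n$ be the span of the words of length at most $n$. We define a left action of $B$ on $L_n$ by induction, starting with multiplication on $L_0=B$. Given the action on $L_n$, there is a surjection
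$$\mu\colon M\otimes_BL_n\to L_{n+1},\qquad e\otimes v\mapsto v,\quad u\otimes v\mapsto uv\quad(u\in U).$$
Extend the action to $L_{n+1}=L_0\oplus\bigoplus_{u\in U}uL_n$ by $b\cdot(uv)=\mu(bu\otimes v)$. This agrees with the previous definition on $L_n$. The identity $b\cdot\mu(w\otimes v)=\mu(bw\otimes v)$ holds for $w\in U$ and for $w=e$, hence for all $w\in M$. Therefore $L_{n+1}$ is a left $B$-module and $\mu$ is left $B$-linear.

In this way $L$ becomes a left $T_B(M)$-module on which $e$ acts as the identity, so $L$ is an $R$-module. A right linear combination of monomials in $U$, applied to the empty word, gives the same combination of words. This proves the claim.

It follows that $R_0=B$ and that the natural surjection $T_B(M/B)\to\gr R$ is bijective. By Lemma \ref{fir}, $R$ embeds in a division ring $B'$. We may assume that $B'$ is generated by $R$ as a division ring, so that $k$ is central in $B'$. The composition $M\to R\to B'$ is the required map.
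\end{proof}

\begin{prop}\label{exist}
For every field $k$ there are a division $k$-algebra $E$ and elements $x,y\in E$ such that the sequence $y_1=y$, $y_{i+1}=[x,y_i]$ is special.
\end{prop}

\begin{proof}
Let $\mathbb F$ be the free field over $k$ on $y_1,y_2,\dots$. Let $B$ be a division $k$-algebra containing $\mathbb F$, and let $(a_j)$ be any sequence in $B$. The homomorphism from $k\langle y_1,y_2,\dots\rangle$ to $B[\e]/(\e^2)$ given by $y_j\mapsto y_j+\e a_j$ inverts all full matrices, because it does so modulo $\e$. By Lemma \ref{free} it extends to $\mathbb F$. Hence there is a $k$-linear derivation $\partial\colon\mathbb F\to B$ with $\partial(y_j)=a_j$ for all $j$.

In particular, $\mathbb F$ has a derivation $\partial_0$ with $\partial_0(y_j)=y_{j+1}$. Let $E_0$ be the division ring of fractions of the Ore extension $\mathbb F[x;\partial_0]$. In $E_0$ we have $[x,y_j]=y_{j+1}$.

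Suppose that $E_n\supseteq E_0$ has been constructed. Embed $E_n$ in $M={\rm End}_k(E_n)$ by left multiplications, which makes $M$ an $E_n$-bimodule. Lemma \ref{pointed} gives a division $k$-algebra $E_{n+1}\supseteq E_n$ and a bimodule map $\pi\colon M\to E_{n+1}$ which is the identity on $E_n$.

Let $(a_j)$ be a sequence in $E_n$, and let $\partial\colon\mathbb F\to E_n$ be the corresponding derivation. Choose a left $\mathbb F$-basis $(v_\nu)$ of $E_n$ and define $\xi\in M$ by
$$\xi\Big(\sum_\nu f_\nu v_\nu\Big)=\sum_\nu\partial(f_\nu)v_\nu.$$
The Leibniz rule gives $\xi f-f\xi=\partial(f)$ in $M$ for all $f\in\mathbb F$. Therefore $[\pi(\xi),y_j]=a_j$ in $E_{n+1}$ for all $j$.

Put $E=\bigcup_nE_n$. For every $a\in E$ and every $i$, the system $[\xi,y_j]=\delta_{ij}a$, $j\ge1$, has a solution $\xi\in E$. Choosing solutions for all $a$ in a $k$-basis of $E$ defines the maps $s_i$.
\end{proof}

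\section{Finitely generated Noetherian local rings}

Fix $E,x,y$ as in Proposition \ref{exist}, and let $K$ and $D$ be as in Section 2. Applied to the coefficients of Laurent series, each $s_i$ becomes a $K$-linear map $D\to D$ of norm at most $1$, and (\ref{special}) still holds. For $m\ge0$, let $V_m$ be the Banach space of sequences $\zeta=(\zeta_i)_{i>m}$ in $D$ that tend to zero, with the supremum norm. Extending by zeros, we regard $V_{m'}$ as a subspace of $V_m$ for $m'\ge m$.

A \emph{family} is a germ $Z$ on some $V_m$ such that, on a neighborhood of the origin,
\begin{equation}\label{family}
[Z(\zeta,t),y_i]=\zeta_i\qquad\text{for all } i>m.
\end{equation}
We call $\widehat Z\in D[[t]]$ its \emph{base point}. The special elements $y_i$ with $i>m$ are the ones that have not yet been used. By (\ref{special}),
$$Z_0(\zeta,t)=\sum_{i\ge1}s_i(\zeta_i)$$
is a family on $V_0$.

A \emph{restriction} of $Z$ is an analytic map $\varphi$, from a neighborhood of the origin of $V_{m'}\times K^d$ to $V_m$ for some $m'\ge m$, such that $\varphi(\zeta,t)_i=\zeta_i$ for all $i>m'$. If $\varphi(0,0)$ is small, then $Z^\varphi$ is again a family. We say that a condition can be arranged \emph{cheaply} if it holds for all members of a sequence of restrictions $\varphi_n$ such that
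$$\varphi_n(0,0)\to0\qquad\text{and}\qquad\widehat{Z^{\varphi_n}}\to\widehat Z.$$
Suppose that we are also given finitely many germs on $V_m$ and finitely many polynomial identities between them. For large $n$, all these germs can be pulled back along $\varphi_n$ and the identities continue to hold. By Lemma \ref{persist}, the stable ones remain stable with the same exponents.

We need two kinds of restrictions.

\begin{lem}\label{settle}
Let $Z$ be a family and let $F$ be a germ, both on $V_m$. Let $\alpha$ be the least index with $F_\alpha\ne0$, or $\infty$ if $F=0$. Then one can cheaply arrange that $F^\varphi$ is stable of exponent $\alpha$.
\end{lem}

\begin{proof}
We may assume that $F\ne0$. The function $F_\alpha$ is continuous and does not vanish identically on any neighborhood of $0$. Since finitely supported sequences are dense in $V_m$, there are arbitrarily small finitely supported $\zeta^0$ with $F_\alpha(\zeta^0)\ne0$. Choose $m'$ beyond the support of $\zeta^0$ and put $\varphi(\zeta,t)=\zeta^0+\zeta$ for $\zeta\in V_{m'}$. Then $F^\varphi$ is stable of exponent $\alpha$. The base point of $Z^\varphi$ is $\sum_\beta Z_\beta(\zeta^0)t^\beta$, which tends to $\widehat Z$ as $\zeta^0\to0$.
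\end{proof}

The next lemma imposes the relation (\ref{cheap}).

\begin{lem}\label{absorb}
Let $Z$ be a family and let $T$ be a germ, both on $V_m$. Then one can cheaply arrange that
$$T^\varphi=h^{-N}[Z^\varphi,y_{m+1}]\qquad\text{for some } N\ge0.$$
\end{lem}

\begin{proof}
Write $V_m=D\times V_{m+1}$, with coordinates $(u,\zeta)$. Introduce a parameter $\e\in K$ and consider the equation
$$u-\e\,T(u,\zeta,t)=0.$$
The derivative of the left side with respect to $u$ at the origin is the identity. By (A2), the equation has an analytic solution $u=\rho(\e,\zeta,t)$ near the origin, and $\rho(0,\zeta,t)=0$. For large $N$, the map
$$\varphi_N(\zeta,t)=(\rho(h^N,\zeta,t),\zeta)$$
is a restriction, and $\varphi_N(0,0)\to0$ as $N\to\infty$. By (\ref{family}),
$$[Z^{\varphi_N},y_{m+1}]=\rho(h^N,\zeta,t)=h^NT^{\varphi_N}.$$
The base point of $Z^{\varphi_N}$ is the Taylor series in $t$ of $Z(\rho(\e,0,t),0,t)$ at $\e=h^N$. By (A3), its coefficients depend continuously on $\e$. At $\e=0$ they are the coefficients of $\widehat Z$.
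\end{proof}

We now come to the inductive construction.

\begin{prop}\label{limit}
Let $k$ be countable and let $\Omega$ be a countable subset of $k[[t]]$. There exists $z\in D[[t]]$ such that the subring $\Lambda$ of $D[[t]]$ generated by $x,y,z,h^{-1}$ has the following properties.
\begin{enumerate}
\item[(i)] $\Lambda$ contains $k[t]$ and $\Omega$.
\item[(ii)] For every $f\in\Lambda$ and all nonzero $g_1,\dots,g_s\in\Lambda$ there are $q_1,\dots,q_s\in\Lambda$ such that
$$\ex\Big(f-\sum_l q_lg_l\Big)\notin\bigcup_l\big(\ex(g_l)+\N^d\big),$$
where the value $\infty$ is allowed. The same holds with $g_lq_l$ in place of $q_lg_l$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be the subring of $K[[t]]$ generated by $k[t]$, $\Omega$, $h$ and $h^{-1}$. It is countable and central in $D[[t]]$. Its elements have bounded coefficients, so they are germs independent of $\zeta$.

Let $\W$ be the free $A$-algebra on three letters $\mathsf x,\mathsf y,\mathsf z$. For $w\in\W$, write $w(Z)$ for the result of substituting $x,y,Z$ for these letters, where $Z$ is a family or an element of $D[[t]]$. For a family $Z$ we have $\widehat{w(Z)}=w(\widehat Z)$ and $w(Z)^\varphi=w(Z^\varphi)$. The map $z\mapsto w(z)$ is continuous on $D[[t]]$. Put
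$$\mathsf y_1=\mathsf y,\qquad \mathsf y_{i+1}=[\mathsf x,\mathsf y_i],\qquad c_{i,N}=h^{-N}[\mathsf z,\mathsf y_i]\in\W\quad(N\ge0).$$

Consider the following requirements on a set $\P\subseteq\W\times(\N^d\cup\{\infty\})$.
\begin{enumerate}
\item[(R1)] For a given $a\in A$, the set $\P$ contains a pair $(c_{i,N}-a,\infty)$.
\item[(R2)] For given $f,g_1,\dots,g_s\in\W$, the set $\P$ contains pairs $(g_1,\alpha_1),\dots,(g_s,\alpha_s)$ and a pair $(f-\sum_lq_lg_l,\beta)$, where $q_l\in\W$ and $\beta\notin\bigcup_{\alpha_l\ne\infty}(\alpha_l+\N^d)$.
\item[(R3)] The same as (R2), with $g_lq_l$ in place of $q_lg_l$.
\end{enumerate}
There are countably many requirements, and we enumerate them.

We construct families $Z_j$, finite sets $\P_0\subseteq\P_1\subseteq\cdots$, and closed and open balls $\mathcal N_0\supseteq\mathcal N_1\supseteq\cdots$ in $D[[t]]$, subject to the following conditions.
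\begin{enumerate}
\item[(a)] $\mathcal N_j$ contains $\widehat{Z_j}$ and has radius at most $2^{-j}$.
\item[(b)] If $(w,\alpha)\in\P_j$, then $w(Z_j)$ is stable of exponent $\alpha$.
\item[(c)] If $(w,\alpha)\in\P_j$ and $\alpha\ne\infty$, then the coefficient of $t^\alpha$ in $w(z')$ is nonzero for every $z'\in\mathcal N_j$.
\item[(d)] $\P_j$ meets the first $j$ requirements.
\end{enumerate}
Start with the family $Z_0$ defined above and with $\P_0=\emptyset$.

Suppose that step $j$ is complete. We shall apply Lemmas \ref{settle} and \ref{absorb} finitely many times. Each restriction is taken so cheap that the base point stays in $\mathcal N_j$ and that all germs, identities and stability statements obtained so far persist. This includes the statements in (b). We denote the current family by $Z$ and keep the names of the germs after pulling them back.

Suppose first that the next requirement is (R1). Apply Lemma \ref{absorb} to $T=a$. Then $(c_{i,N}-a)(Z)=0$ for some $i$ and $N$. We add $(c_{i,N}-a,\infty)$ to $\P_j$.

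Suppose now that it is (R2). By Lemma \ref{settle} we make $g_1(Z),\dots,g_s(Z)$ stable, of exponents $\alpha_1,\dots,\alpha_s$. Put $\Gamma=\bigcup_{\alpha_l\ne\infty}(\alpha_l+\N^d)$. Lemma \ref{div} gives
$$f(Z)=\sum_lQ_l\,g_l(Z)+H,\qquad H_\gamma=0\ \text{ for }\gamma\in\Gamma,$$
where we take $Q_l=0$ if $\alpha_l=\infty$. Apply Lemma \ref{settle} to $H$. It becomes stable of some exponent $\beta\notin\Gamma$. Next apply Lemma \ref{absorb} to $Q_1,\dots,Q_s$ in turn. Afterwards $Q_l=q_l(Z)$, where each $q_l\in\W$ has the form $c_{i,N}$. Thus
$$\Big(f-\sum_lq_lg_l\Big)(Z)=H,$$
and this germ is still stable of exponent $\beta$. We add the pairs $(g_l,\alpha_l)$ and $(f-\sum_lq_lg_l,\beta)$ to $\P_j$. The case of (R3) is symmetric.

Let $Z_{j+1}$ and $\P_{j+1}$ be the resulting family and set. They satisfy (b) and (d). By (b), the nonvanishing required in (c) holds at $z'=\widehat{Z_{j+1}}$. By continuity it holds on a small ball $\mathcal N_{j+1}\subseteq\mathcal N_j$ around this point. This completes the inductive step.

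The base points $\widehat{Z_j}$ converge to an element $z\in\bigcap_j\mathcal N_j$. We claim that
\begin{equation}\label{exlim}
\ex(w(z))=\alpha\qquad\text{whenever }(w,\alpha)\in\bigcup_j\P_j.
\end{equation}
Indeed, by (b), the coefficients of $w(\widehat{Z_j})$ below $\alpha$ vanish for all large $j$. If $\alpha=\infty$, this means all coefficients. Hence the same coefficients of $w(z)$ vanish. If $\alpha\ne\infty$, the coefficient of $t^\alpha$ in $w(z)$ is nonzero by (c).

By (R1) and (\ref{exlim}), every $a\in A$ has the form $h^{-N}[z,y_i]$ with $N\ge0$. So $A$ lies in the ring $\Lambda$ generated by $x,y,z,h^{-1}$. This proves (i) and shows that $\Lambda=\{w(z)\mid w\in\W\}$. Now (ii) follows from (R2), (R3) and (\ref{exlim}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\Lambda$ be given by Proposition \ref{limit}, for any choice of $\Omega$. It is a domain, being a subring of $D[[t]]$. It satisfies (a), and $k[t]$ lies in its center.

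Let $I$ be a nonzero left ideal of $\Lambda$. The set of exponents of nonzero elements of $I$ is closed under addition of elements of $\N^d$. By Dickson's lemma it equals $\bigcup_l(\ex(g_l)+\N^d)$ for some nonzero $g_1,\dots,g_s\in I$. Given $f\in I$, choose $q_1,\dots,q_s$ as in (ii). The element $f-\sum_lq_lg_l$ lies in $I$, but its exponent is not in this union. Hence it is zero, and $I=\sum_l\Lambda g_l$. The same argument applies to right ideals, so $\Lambda$ is Noetherian.

Suppose that $g\in\Lambda$ has nonzero constant term. Then $\ex(g)+\N^d=\N^d$. Applying (ii) on both sides with $f=1$ shows that $g$ is a unit of $\Lambda$. The series in $\Lambda$ with zero constant term form a proper ideal. Therefore $\Lambda$ is local, and this ideal is $J=J(\Lambda)$.

Let $I_n$ be the set of series in $\Lambda$ all of whose monomials have total degree at least $n$. Apply (ii) to $f\in I_n$ and to the monomials $t^\alpha$ with $|\alpha|=n$. The remainder lies in $I_n$ and has no exponent of total degree at least $n$, so it is zero. Thus
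\begin{equation}\label{powers}
I_n=\sum_{|\alpha|=n}t^\alpha\Lambda=J^n.
\end{equation}
For $n=1$ this gives (b). By (\ref{powers}), taking the homogeneous part of degree $n$ embeds $J^n/J^{n+1}$ in $D[t]$. The image is $\sum_{|\alpha|=n}\Delta t^\alpha$, where $\Delta\cong\Lambda/J$ is the ring of constant terms. This gives (c).

Finally, let $d=1$. By (\ref{powers}), a nonzero element of exponent $n$ equals $t_1^ng$, where $g\in\Lambda$ has nonzero constant term and is therefore a unit. So every nonzero one-sided ideal is generated by a power of $t_1$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Let $k$ be countable and take $\Lambda$ with $d=1$. It is an affine Noetherian $k$-algebra, and $t_1\in J(\Lambda)$ is not nilpotent. Together with the theorems of Amitsur and Levitzki, this proves Corollary \ref{cor1}.

The ring $Q=\Lambda[t_1^{-1}]$ is an affine division algebra. As in \cite{He}, put
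$$T=\begin{pmatrix}\Lambda&Q\\0&Q\end{pmatrix}.$$
This algebra is generated by the three matrix units and the generators of the two diagonal corners. It is right Noetherian, because $\Lambda$ and $Q$ are right Noetherian and the upper right corner is a cyclic right $Q$-module. For all $n\ge1$ we have
$$J(T)^n=\begin{pmatrix}t_1^n\Lambda&Q\\0&0\end{pmatrix},$$
so $\bigcap_nJ(T)^n\ne0$.
\end{proof}

\section{Flat extensions of commutative local rings}

In this section we deduce Theorem \ref{main2}, using the freedom in the choice of $\Omega$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $c_1,\dots,c_d$ generate $\m$, where $d\ge1$. By Cohen's structure theorem \cite[Theorem 28.3]{Ma}, the completion $\widehat C$ has a coefficient field $k\cong C/\m$, which is countable. Hence there is a surjection $\pi\colon k[[t]]\to\widehat C$ with $\pi(t_i)=c_i$. Let $I=\ker\pi$.

Choose a countable subring $\Omega\subseteq k[[t]]$ which contains $k[t]$, a finite generating set of $I$, and a preimage of every element of $C$. Let $\Lambda$ be the corresponding ring from Proposition \ref{limit}, and let $J=J(\Lambda)$. Put
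$$I_0=I\cap\Omega,\qquad R=\Lambda/I_0\Lambda.$$
The set $I_0$ is central in $\Lambda$ and lies in $J$. So $R$ is a Noetherian local ring generated by four elements. The inclusion $C\subseteq\pi(\Omega)\cong\Omega/I_0$ gives a homomorphism from $C$ to the center of $R$. It sends $c_i$ to the image of $t_i$, so $J(R)=\m R$.

It remains to prove flatness. Fix $n\ge1$ and let $P_n=k[t]/(t)^n$. By part (c) of Theorem \ref{main1}, lifts of a $k$-basis of $\Delta$ form a basis of $\Lambda/J^n$ over $P_n$. By (\ref{powers}), the ring $\Omega$ acts on $\Lambda/J^n$ through the truncation map $\Omega\to P_n$. The ideals $I_0$ and $I$ have the same image $\bar I$ in $P_n$, and $P_n/\bar I\cong C/\m^n$. Therefore
$$R/\m^nR\cong(\Lambda/J^n)\otimes_{P_n}(P_n/\bar I)$$
is a nonzero free $C/\m^n$-module.

For every ideal $\mathfrak a$ of $C$, the left $R$-module $\mathfrak a\otimes_CR$ is finitely generated. The ideal $\m R=J(R)$ is generated by central elements of the Noetherian ring $R$, so the Artin--Rees lemma holds for it. Together with Nakayama's lemma, this shows that $\mathfrak a\otimes_CR$ is $\m$-adically separated.

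The local criterion for flatness \cite[Theorem 22.3]{Ma} says that a $C$-module $M$ is flat if every $\mathfrak a\otimes_CM$ is $\m$-adically separated and every $M/\m^nM$ is flat over $C/\m^n$. Hence $R$ is flat over $C$. It is faithfully flat because $R\ne\m R$. In particular, the map $C\to R$ is injective.
\end{proof}

\section{Some further questions}

Countability of $k$ entered the proof only through the enumeration of the requirements, and Amitsur's theorem shows that it cannot be dropped. Other features of the construction may be avoidable. The rings of Theorem \ref{main1} contain the free algebra on $y_1,y_2,\dots$, so they have exponential growth, and we obtain them by imposing infinitely many relations.

\begin{quest}
Is the Jacobson radical of an affine Noetherian algebra nilpotent if the algebra has finite Gelfand--Kirillov dimension? Is it nilpotent if the algebra is finitely presented?
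\end{quest}

We used a coefficient field in Section 5, and our argument does not cover mixed characteristic.

\begin{quest}
Does Theorem \ref{main2} hold for $C=\mathbb Z_{(p)}$?
\end{quest}

Finally, the rings of Theorems \ref{main1} and \ref{main2} satisfy $\bigcap_nJ^n=0$, and the algebra of Corollary \ref{cor2} is Noetherian on one side only. Thus our results do not decide Jacobson's conjecture for two-sided Noetherian rings.

\end{document}
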